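\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{{\rm e}}
\newcommand{\I}{{\rm i}}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tc}{\widetilde\chi}
\newcommand{\T}{\mathcal T}
\newcommand{\h}{\mathfrak h}

\begin{document}

\title[Failure of asymptotic completeness]
{Failure of asymptotic completeness for square integrable pair potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that asymptotic completeness can fail for three or more quantum particles in $\R^3$ with a smooth, bounded, square integrable pair potential. More generally, in every dimension $d\ge2$ there are counterexamples of arbitrarily small norm in $L^p\cap L^\infty$ for all $p$ above an explicit exponent $p_d<(d+1)/2$. Hence the two-body completeness theorem of Ionescu and Schlag does not extend to many-body systems. The masses are arbitrary, and the particles may be bosons or fermions. In the additional scattering channel, two particles separate at a sublinear rate. Their relative motion has a negative effective mass, which cancels the diffraction of their centre of mass.
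\end{abstract}

\maketitle

\section{Introduction}

Asymptotic completeness is the statement that every state of a quantum $N$-body system eventually splits into bound clusters which move freely. For pair potentials of size $O(|r|^{-\mu})$ with $\mu>1$, it was proved for all $N$ by Sigal and Soffer \cite{SS}, see also \cite{Gr,Ya93,Sk}. Derezi\'nski \cite{De} covered long-range potentials with $\mu>\sqrt3-1$. These theorems require the potentials to decay at a given rate uniformly in all directions.

Other parts of scattering theory need only integrability. The channel wave operators exist for all pair potentials in $L^2(\R^3)$, as Hack \cite{Hk} showed in 1959, see also \cite[Section XI.5]{RS3}. For two particles, Ionescu and Schlag \cite{IS} proved completeness for potentials in $L^2(\R^3)$ and, more generally, in $L^p(\R^d)$ with $d\ge2$, $d/2<p\le(d+1)/2$. For three or more particles, the completeness results under integrability assumptions that we know of concern potentials in $L^{d/2-\eps}\cap L^{d/2+\eps}$. They assume weak coupling \cite{IO}, or $N=3$ and spectral conditions on the subsystems \cite{Th}. To our knowledge, it has remained open whether square integrability, or the condition of \cite{IS} in general, implies completeness for $N\ge3$.

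In this paper we answer this question in the negative. We consider the operator
\begin{equation}\label{H}
H=-\sum_{j=1}^N\frac1{2m_j}\Delta_{r_j}+\sum_{i<j}V_{ij}(r_i-r_j)
\end{equation}
in $L^2(\R^{dN})$, with masses $m_j>0$ and bounded real-valued potentials $V_{ij}$. Our main result, Theorem \ref{main}, states that if $d\ge2$, $N\ge3$ and
\begin{equation}\label{pd}
p>p_d:=\frac{d+5+\sqrt{25d^2-2d+13}}{12},
\end{equation}
then completeness fails with $V_{ij}=V$ for some smooth even function $V$ of arbitrarily small norm in $L^p\cap L^\infty$. One has $d/2<p_d<(d+1)/2$, and in particular
\[
p_3=\frac{4+\sqrt{58}}6=1.935\ldots<2 .
\]
We do not claim that $p_d$ is optimal. We also prove that such potentials are dense among the even real functions in $L^p$, and that the additional states occur for bosons and for fermions. Moreover, two non-zero pair potentials suffice, one non-negative and the other short-range in the classical sense.

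The closest earlier results are due to Yafaev. He found additional channels for two particles with an anisotropic potential \cite{Ya79}, and for three particles with slowly decaying long-range potentials \cite{Ya96}. We follow him in guiding a wave packet along a widening region and in applying Cook's method to a self-similar approximate solution. For two particles, however, the uncertainty principle limits this approach. A guide of width $t^\alpha$ at distance $t$ needs a potential of height at least $t^{-2\alpha}$ if $\alpha\le1/2$, and at least $t^{2\alpha-2}$ if $\alpha\ge1/2$. The best choice $\alpha=1/2$ leads to $p>(d+1)/2$, in agreement with \cite{IS}.

Our construction uses the third particle to get below this limit. The position of particle $1$ relative to particle $3$ is a sum $y+\eta$, where $y$ describes the centre of mass of the pair $(1,2)$ and $\eta$ its internal motion. We let $V_{12}$ be a slowly varying lattice which gives $\eta$ an effective mass almost opposite to the mass of $y$. The sum $y+\eta$ then hardly spreads, and a potential $V_{13}$ of height close to $t^{-1}$ keeps it in a guide of width $t^\alpha$ with $\alpha<1/2$. Cancelling quantum fluctuations against a reference system of negative mass is an idea from measurement theory \cite{TC,PH}, where lattices have also been proposed as the source of the negative mass \cite{ZMZ}. To make it work here, we use two-scale expansions \cite{AP} and Gaussian wave packets \cite{Hg}. All estimates needed are proved below.

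The paper is organized as follows. In Section \ref{sec main} we state Theorem \ref{main} and derive it from the existence of a wave packet in two variables, Proposition \ref{packet}. Section \ref{sec var} treats potentials with additional structure and identical particles. The lattice is analysed in Section \ref{sec lattice}, and the wave packet is constructed in Section \ref{sec packet}.

We use the following terminology and notation. A \emph{channel} is a partition of $\{1,\dots,N\}$ into clusters, together with an $L^2$-eigenfunction of the internal Hamiltonian of each cluster with more than one element. The partition with a single cluster is allowed. Let $\phi$ be the product of these eigenfunctions, $\lambda$ the sum of their eigenvalues, and $K$ the kinetic energy of the centres of mass of the clusters. We call $\psi\in L^2(\R^{dN})$ a \emph{channel state} if, for some channel and some square integrable function $f$ of these centres of mass,
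\begin{equation}\label{channel}
\big\|\e^{-\I tH}\psi-\e^{-\I t\lambda}\phi\otimes\e^{-\I tK}f\big\|\to0,\quad t\to+\infty .
\end{equation}
When the channel wave operators exist, the channel states are the vectors in their ranges. The operator $H$ is \emph{asymptotically complete} if the channel states span a dense subspace. It makes no difference for this property whether the total centre of mass is removed.

The symbol $\|\cdot\|$ denotes the $L^2$-norm in the spatial variables and $\|\cdot\|_p$ the $L^p$-norm. We fix a smooth function $\zeta:\R\to[0,1]$ which equals $1$ on $[-1/2,1/2]$ and vanishes outside $[-1,1]$. Estimates in $t$ refer to $t\to+\infty$ and are uniform in the parameter $k$.

\section{Pair potentials in $L^p$}\label{sec main}

In this section we construct states in which particles $1$ and $2$ neither stay together nor separate with non-zero velocity.

\begin{theorem}\label{main}
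Let $d\ge2$, $N\ge3$, $m_1,\dots,m_N>0$, $p_d<p<\infty$ and $\eps_0>0$. Then there is an even real-valued $V\in C^\infty(\R^d)$, vanishing at infinity, with
\[
\|V\|_p+\|V\|_\infty<\eps_0,
\]
such that the operator \eqref{H} with $V_{ij}=V$ is not asymptotically complete.

More precisely, there are $\beta\in(1/2,1)$, $C>1$ and an infinite-dimensional closed subspace $\mathcal N$, invariant under $\e^{-\I tH}$, such that
\begin{equation}\label{sub}
\lim_{t\to+\infty}\big\|\mathbf 1_{\{C^{-1}t^\beta\le|r_1-r_2|\le Ct^\beta\}}\,\e^{-\I tH}\psi\big\|=\|\psi\|,\quad\psi\in\mathcal N,
\end{equation}
and $\mathcal N$ is orthogonal to all channel states.
\end{theorem}

The construction depends on two parameters $0<\delta<1/7$ and $0<\eps\le\delta/3$. We set
\begin{equation}\label{exps}
\alpha:=\frac{1-\delta}2+\eps,\qquad\beta:=\frac{1+\delta}2+\eps,\qquad\rho:=\frac{2-3\beta-\eps}{\beta}.
\end{equation}
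Then $0<\alpha<1/2<\beta<1$, $0<\rho<1$ and
\begin{equation}\label{rel}
\alpha+\beta=1+2\eps,\qquad\beta-\alpha=\delta,\qquad2\rho\beta=1-3\delta-8\eps .
\end{equation}
The next proposition describes the motion in one transverse direction. The parameter $k$ will be the longitudinal velocity. The proof is given in Section \ref{sec packet}.

\begin{proposition}\label{packet}
Let $\nu>0$ and let $\delta$, $\eps$ be as above. There exist a real-valued $U_0\in C^\infty([2,\infty))$ with $U_0(\eta)=O(\eta^{-2\rho})$, a function
\begin{equation}\label{w}
w(z,x)=\tfrac12A\,z^{\delta-2}(x-x_*z^\alpha)^2,\qquad A>0,\quad x_*\in\R,
\end{equation}
a compact interval $I\subset[1/2,2]$ of positive length, smooth functions $X:I\to\R$ and $Y:I\to[1/2,4/3]$ with $X(k)\ne x_*k^\alpha$, and a smooth function $\varphi(t,k;y,\eta)$, defined for large $t$, $k\in I$ and $(y,\eta)\in\R^2$, such that the following hold:
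\begin{itemize}
\item[\rm i)] On the support of $\varphi(t,k;\cdot)$,
\begin{equation}\label{supp}
|y+\eta-X(k)t^\alpha|\le t^{\alpha-\eps/2},\qquad|\eta-Y(k)t^\beta|\le t^{\beta-\eps/2}.
\end{equation}
\item[\rm ii)] $\|\varphi\|\to1$, $\|\pa_t\varphi\|=O(t^{2\eps-1})$ and $\|\pa_k^j\varphi\|=O(t^{2\eps j})$ for $j=1,2$.
\item[\rm iii)] With $h(t,k):=-\frac12\pa_y^2-\frac\nu2\pa_\eta^2+U_0(\eta)+w(kt,y+\eta)$,
\[
\|(h(t,k)-\I\pa_t)\varphi\|=O(t^{-1-\eps}).
\]
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: Parameters and coordinates.} The polynomial
\[
1-(5d+1)\delta+3(d-1)\delta^2
\]
is positive at $\delta=0$ and negative at $\delta=1/7$. Let $\delta\in(0,1/7)$ be its smaller root. By \eqref{pd},
\[
2p_d=d+1-(d-1)\delta,\qquad2p_d(1-3\delta)=d+(d-1)\delta .
\]
Since $p>p_d$ and $\delta<1/7$, the inequalities
\begin{equation}\label{cond}
p(1-2\eps)>1+(d-1)\alpha,\qquad2p\rho\beta>(d-1)\beta+\tfrac12+\eps,\qquad2\rho>1
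\end{equation}
hold for $\eps=0$. We fix $\eps\in(0,\delta/3]$ so small that they remain true.

Let $M:=((m_1+m_2)^{-1}+m_3^{-1})^{-1}$ and $c:=m_2/(m_1+m_2)$. We replace $r_1,r_2,r_3$ by their centre of mass $r_0$, with mass $m_0:=m_1+m_2+m_3$, and by
\[
y:=\sqrt M\Big(\frac{m_1r_1+m_2r_2}{m_1+m_2}-r_3\Big),\qquad\eta:=c\sqrt M\,(r_1-r_2).
\]
The constant Jacobian is absorbed into the measure. With $x:=y+\eta$, we have
\[
\sqrt M\,(r_1-r_3)=x,\qquad\sqrt M\,(r_2-r_3)=x-\eta/c .
\]
Let $J:=\{0\}\cup\{j:4\le j\le N\}$. The kinetic energy becomes
\[
-\frac12\Delta_y-\frac\nu2\Delta_\eta-\sum_{j\in J}\frac1{2m_j}\Delta_{r_j},\qquad\nu:=Mc^2(m_1^{-1}+m_2^{-1}).
\]
We apply Proposition \ref{packet} with this $\nu$. Subscripts on $x$, $y$, $\eta$ denote Cartesian components.

\emph{Step 2: The potential.} Let $\tau:=(1/2+\eps)/\beta<1$ and $C_0:=8(1+\max|X|)$. For $R\ge5$ define
\begin{align*}
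\mathcal A&:=\{\eta\in\R^d:\ \eta_1\ge R,\ |\eta_d|\le\eta_1^\tau,\ |\eta_j-\eta_1|\le\eta_1/2\text{ for }j<d\},\\
\mathcal B&:=\{x\in\R^d:\ x_d\ge R,\ |x_j|\le C_0x_d^\alpha\text{ for }j<d\}.
\end{align*}
Let $\mathcal A'$, $\mathcal B'$ be the smaller sets obtained by doubling $R$ and halving the right hand sides of the other inequalities. Choose smooth functions $\zeta_{\mathcal A},\zeta_{\mathcal B}:\R^d\to[0,1]$ which are supported in $\mathcal A$, $\mathcal B$ and equal $1$ on $\mathcal A'$, $\mathcal B'$, respectively. We set
\[
U(\eta):=\zeta_{\mathcal A}(\eta)\Big(\sum_{j<d}U_0(\eta_j)+\frac{\eta_1^{-2/\beta}\eta_d^2}{2\nu}\Big),\qquad
W(x):=\zeta_{\mathcal B}(x)\sum_{j<d}w(x_d,x_j),
\]
and
\begin{equation}\label{V}
V(r):=U(c\sqrt M\,r)+U(-c\sqrt M\,r)+W(\sqrt M\,r)+W(-\sqrt M\,r).
\end{equation}
On $\mathcal A$ we have $\eta_1^{-2/\beta}\eta_d^2\le\eta_1^{(2\eps-1)/\beta}\le\eta_1^{-2\rho}$ by \eqref{rel}. Hence, with constants independent of $R$,
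\begin{equation}\label{size}
|U(\eta)|\le C\eta_1^{-2\rho}\ \text{ on }\mathcal A,\qquad0\le W(x)\le Cx_d^{2\eps-1}\ \text{ on }\mathcal B .
\end{equation}
It follows that
\[
\|U\|_p^p\le C\int_R^\infty z^{-2p\rho+d-2+\tau}\rd z,\qquad
\|W\|_p^p\le C\int_R^\infty z^{-p(1-2\eps)+(d-1)\alpha}\rd z .
\]
Both integrals converge by \eqref{cond}. We fix $R$ so large that $\|V\|_p+\|V\|_\infty<\eps_0$.

\emph{Step 3: The region occupied at time $t$.} We introduce the velocities
\[
k:=y_d/t,\qquad\kappa=(\kappa_j)_{j\in J},\quad\kappa_j:=r_j/t .
\]
Let $\mathbf e:=(1,\dots,1)\in\R^d$. Let $\mathcal O$ be the set of all $\kappa$ with $|\kappa_j-jL\mathbf e|<1$ for $j\in J$, where $L$ is chosen below. Let $\Sigma_t$ be the set of configurations for which $k\in I$, $\kappa\in\mathcal O$, $|\eta_d|\le t^{(1+\eps)/2}$, and $(y_j,\eta_j)$ satisfies \eqref{supp} for all $j<d$. We claim that, for large $t$,
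\begin{equation}\label{onS}
\sum_{i<j}V(r_i-r_j)=\sum_{j<d}\big(U_0(\eta_j)+w(x_d,x_j)\big)+\frac{\eta_1^{-2/\beta}\eta_d^2}{2\nu}\quad\text{on }\Sigma_t .
\end{equation}

On $\Sigma_t$ we have $\eta\in\mathcal A'$ and $x\in\mathcal B'$, so the right hand side of \eqref{onS} is $U(\eta)+W(x)$. We must show that all other terms on the left vanish. Clearly $U(-\eta)=W(-x)=0$. Next, $W(\pm\eta/c)=0$ because $|\eta_d|=o(\eta_1)$, and $U(\pm cx)=0$ because $|x_1|=o(x_d)$. The first component of $x-\eta/c$ has exact order $t^\beta$, and the last has exact order $t$. Since $\alpha<\beta<1$, this gives $V(r_2-r_3)=0$.

Finally, let $j\ge4$ and $1\le i<j$. On $\Sigma_t$ the vectors $r_1/t$, $r_2/t$, $r_3/t$ are bounded by a constant $C_1\ge1$ independent of $L$. We fix $L:=4C_1$. Then $(r_j-r_i)/t$ is within distance $L/2$ of a positive integer multiple of $L\mathbf e$. Thus all components of $r_j-r_i$ have exact order $t$, and $V(r_i-r_j)=0$ since $\alpha,\tau<1$. This proves \eqref{onS}.

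\emph{Step 4: The approximate solution.} Since $Y\le4/3<2^\beta$, we may define $\omega(k):=(Y(k)^{-2/\beta}-1/4)^{1/2}>0$. The normalized Gaussian
\[
\Big(\frac{\omega}{\pi\nu}\Big)^{1/4}t^{-1/4-\I\omega/2}\exp\Big(\Big(\frac\I2-\omega\Big)\frac{\eta_d^2}{2\nu t}\Big)
\]
is annihilated by $h_0(t,k)-\I\pa_t$, where
\[
h_0(t,k):=-\frac\nu2\pa_{\eta_d}^2+\frac{(Y(k)t^\beta)^{-2/\beta}\eta_d^2}{2\nu}.
\]
Let $\varphi_0(t,k;\eta_d)$ be its product with $\zeta(t^{-(1+\eps)/2}\eta_d)$. Then $\varphi_0$ satisfies the estimates in Proposition \ref{packet} ii). Moreover, $\|\eta_d^2\varphi_0\|=O(t)$, and $\|(h_0-\I\pa_t)\varphi_0\|$ decays faster than any power of $t$. Put
\[
\Phi:=\varphi_0(t,k;\eta_d)\prod_{j<d}\varphi(t,k;y_j,\eta_j),\qquad H_\perp:=h_0+\sum_{j<d}h^{(j)},
\]
where $h^{(j)}$ is $h(t,k)$ acting in the variables $(y_j,\eta_j)$. By the product rule, $\Phi$ satisfies the estimates in Proposition \ref{packet} ii), and
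\begin{equation}\label{e1}
\|(H_\perp-\I\pa_t)\Phi\|=O(t^{-1-\eps}).
\end{equation}

Let $n:=1+d(N-2)$ and $E(k,\kappa):=\frac12k^2+\frac12\sum_{j\in J}m_j|\kappa_j|^2$. For smooth $f$ with compact support in the interior of $I\times\mathcal O$, we define
\[
\Psi_f(t):=t^{-n/2}\,\e^{\I tE(k,\kappa)}f(k,\kappa)\,\Phi,\qquad k=y_d/t,\quad\kappa_j=r_j/t .
\]
This is a smooth function with compact support in $\Sigma_t$, and $\|\Psi_f(t)\|\to\|f\|_2$.

Let $K_0:=-\frac12\pa_{y_d}^2-\sum_{j\in J}(2m_j)^{-1}\Delta_{r_j}$, and let $\widetilde K_0$ be the same operator in the variables $(k,\kappa)$. Direct differentiation gives
\[
(K_0-\I\pa_t)\Psi_f=t^{-n/2}\e^{\I tE}\big(t^{-2}\widetilde K_0-\I\pa_t\big)(f\Phi),
\]
where $\pa_t$ on the right is taken at fixed $(k,\kappa)$. The term containing $\widetilde K_0$ has norm $O(t^{4\eps-2})$.

By \eqref{onS}, the difference $H-K_0-H_\perp$ acts on $\Psi_f$ as multiplication by
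\[
\sum_{j<d}\big(w(kt+\eta_d,x_j)-w(kt,x_j)\big)+\big(\eta_1^{-2/\beta}-(Yt^\beta)^{-2/\beta}\big)\frac{\eta_d^2}{2\nu}.
\]
On $\Sigma_t$ the sum is $O(t^{2\eps-2}|\eta_d|)=O(t^{-3/2+5\eps/2})$. The coefficient of $\eta_d^2$ is $O(t^{-2-\eps/2})$ by \eqref{supp}, and $\|\eta_d^2\Psi_f\|=O(t)$. Together with \eqref{e1} and $\eps<1/21$, these estimates yield
\begin{equation}\label{cook}
\|(H-\I\pa_t)\Psi_f(t)\|=O(t^{-1-\eps/2}).
\end{equation}

\emph{Step 5: The subspace $\mathcal N$.} By \eqref{cook}, the derivative of $\e^{\I tH}\Psi_f(t)$ is integrable at infinity. Hence
\[
\Omega f:=\lim_{t\to+\infty}\e^{\I tH}\Psi_f(t)
\]
exists and extends to an isometry $\Omega:L^2(I\times\mathcal O)\to L^2(\R^{dN})$. Let $\mathcal N$ be its range.

Differentiating $\Psi_f$ at fixed positions, we find $\|\I\pa_t\Psi_f-\Psi_{Ef}\|=O(t^{2\eps-1})$. By \eqref{cook}, $\|H\Psi_f-\Psi_{Ef}\|\to0$. Since $H$ is closed and $E$ is bounded on $I\times\mathcal O$, it follows that $H\Omega=\Omega E$. Thus $\e^{-\I tH}\Omega=\Omega\,\e^{-\I tE}$, and $\mathcal N$ is invariant.

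By the definition of $\Omega$ and by density,
\begin{equation}\label{conc}
\|(1-\mathbf 1_{\Sigma_t})\,\e^{-\I tH}\psi\|\to0,\quad\psi\in\mathcal N .
\end{equation}
As $|\eta|$ has exact order $t^\beta$ on $\Sigma_t$, this proves \eqref{sub}.

\emph{Step 6: Orthogonality.} Let $\Pi_t$ be the projection in \eqref{sub}, and let $\psi'$ be a channel state. We show that $\|\Pi_t\e^{-\I tH}\psi'\|\to0$. By \eqref{channel}, we may replace $\e^{-\I tH}\psi'$ by $\phi\otimes\e^{-\I tK}f$.

If particles $1$ and $2$ belong to the same cluster, the distribution of $r_1-r_2$ in this state does not depend on $t$, and the claim follows from $\beta>0$. Otherwise, $r_1-r_2$ is the difference of two freely moving centres of mass, plus internal variables whose distribution does not depend on $t$. Then $(r_1-r_2)/t$ converges in distribution to the relative velocity of the two clusters. This limit distribution has a density, so the claim follows from $\beta<1$.

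Consequently, for $\psi\in\mathcal N$,
\[
|(\psi,\psi')|\le\|(1-\Pi_t)\e^{-\I tH}\psi\|\,\|\psi'\|+\|\psi\|\,\|\Pi_t\e^{-\I tH}\psi'\|\to0 .\qedhere
\]
\end{proof}

\begin{remark}
Let $p\le(d+1)/2$. Then every two-body subsystem in Theorem \ref{main} has complete wave operators and no singular continuous spectrum \cite[Theorem 1.3]{IS}, and it has no positive eigenvalues \cite{KT}. Moreover, $\||V|^{1/2}\psi_t\|^2$ is integrable in $t$ for every two-body solution $\psi_t$ with energy in a compact subset of $(0,\infty)$ \cite[Corollary 1.5]{IS}.

This last estimate breaks down for three particles. Since $X(k)\ne x_*k^\alpha$, we have $V(r_1-r_3)\ge c_0t^{2\eps-1}$ on $\Sigma_t$ for large $t$, with some $c_0>0$. By \eqref{conc},
\[
\int_0^\infty\big\||V(r_1-r_3)|^{1/2}\e^{-\I tH}\psi\big\|^2\rd t=\infty,\quad\psi\in\mathcal N\setminus\{0\},
\]
although particles $1$ and $3$ separate with non-zero velocity.
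\end{remark}

\begin{remark}
For $N=3$ the variable $r_0$ may be omitted from the proof. One obtains an isometry $L^2(I)\to L^2(\R^{2d})$ which intertwines multiplication by $k^2/2$ with the Hamiltonian in the centre of mass frame. Hence the channel states do not even span the absolutely continuous subspace of that operator.
\end{remark}

\section{Additional structure and identical particles}\label{sec var}

In this section we draw three further conclusions from the proof of Theorem \ref{main}. Throughout, $d\ge2$, $N\ge3$ and $p_d<p<\infty$. The first conclusion is that a single pair potential outside the class of \cite{SS} is enough.

\begin{corollary}
For arbitrary masses there are smooth real-valued $V_{12}$, $V_{13}$, of arbitrarily small norm in $L^p\cap L^\infty$, with
\[
V_{12}(r)=O(|r|^{-\mu})\ \text{ for some }\mu>1,\qquad V_{13}\ge0,
\]
such that \eqref{H}, with all other $V_{ij}$ equal to zero, is not asymptotically complete.
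\end{corollary}

\begin{proof}
Take $V_{12}(r):=U(c\sqrt M\,r)$ and $V_{13}(r):=W(\sqrt M\,r)$. The bounds, with $\mu=2\rho$, follow from \eqref{cond} and \eqref{size}. The total potential on $\Sigma_t$ is still given by the right hand side of \eqref{onS}, so Steps 4--6 apply.
\end{proof}

\begin{corollary}
For arbitrary masses, the smooth bounded even potentials $V$ for which \eqref{H} with $V_{ij}=V$ is not asymptotically complete are dense among the even real functions in $L^p(\R^d)$.
\end{corollary}

\begin{proof}
On $\Sigma_t$ all distances $|r_i-r_j|$ tend to infinity uniformly. Hence \eqref{onS} remains true for large $t$ if an even real function in $C_0^\infty(\R^d)$ is added to \eqref{V}. Since $\eps_0$ is arbitrary, the claim follows.
\end{proof}

\begin{corollary}
Let all masses be equal and let $V$ be given by \eqref{V}. Then the symmetric and the antisymmetric subspace of $L^2(\R^{dN})$ each contain an infinite-dimensional subspace which is orthogonal to all channel states.
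\end{corollary}

\begin{proof}
For large $t$, the labels of a configuration in $\Sigma_t$ can be recovered from the set of positions. Indeed, particle $j\ge4$ is the only one within distance $t$ of $jLt\mathbf e$. Among the remaining three, particles $1$ and $2$ form the closest pair, and $r_1-r_2$ has a positive first component. Thus the images of $\Sigma_t$ under the $N!$ permutations are disjoint.

Permutations commute with $H$, so \eqref{conc} shows that the permuted copies of $\mathcal N$ are mutually orthogonal. Symmetrization and antisymmetrization are therefore injective on $\mathcal N$. Their images are orthogonal to all channel states, because the set of channel states is invariant under permutations.
\end{proof}

\section{Slowly varying lattices with negative effective mass}\label{sec lattice}

In this section we construct a potential $v$ on a half-line such that $-\pa_\eta^2+v$ acts on slowly varying envelopes like $+\gamma\,\pa_\eta^2$, with a prescribed positive coefficient $\gamma$.

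We begin with an explicit family of periodic operators. For $s\in(0,1)$ and $\theta\in\R$ set
\[
g:=(1-s\cos^2\theta)^{-1/2},\qquad\chi_0:=g\cos\theta,\qquad\chi_1:=-s^{-1}g\sin\theta,
\]
and
\[
v_0:=3sg^4\sin^2\theta-g^2,\qquad L_s:=-\pa_\theta^2+v_0,\qquad\gamma(s):=\big((1-s)^{-1/2}-1\big)^{-1}.
\]
Note that $\gamma$ is a diffeomorphism from $(0,1)$ onto $(0,\infty)$.

\begin{lemma}\label{cell}
There is a smooth function $\chi_2(\theta,s)$, $2\pi$-periodic in $\theta$, such that
\[
L_s\chi_0=0,\qquad L_s\chi_1=2\pa_\theta\chi_0,\qquad L_s\chi_2=2\pa_\theta\chi_1+(1+\gamma(s))\chi_0 .
\]
\end{lemma}

\begin{proof}
We have $\pa_\theta\chi_0=-g^3\sin\theta$, and a second differentiation gives $L_s\chi_0=0$. Since $\chi_0^{-2}=\pa_\theta(\tan\theta-s\theta)$, reduction of order yields the second solution
\[
\chi_0\,(\tan\theta-s\theta)=-s(\chi_1+\theta\chi_0).
\]
Hence $L_s\chi_1=-L_s(\theta\chi_0)=2\pa_\theta\chi_0$. The second solution is unbounded, so the kernel of $L_s$ on periodic functions is spanned by $\chi_0$.

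Let $\langle\cdot\rangle$ denote the mean over a period. From
\[
\chi_0\,\pa_\theta\chi_1-\chi_1\,\pa_\theta\chi_0=-g^2/s,\qquad g^2=1+s\chi_0^2,\qquad\langle g^2\rangle=(1-s)^{-1/2},
\]
we obtain $2\langle\chi_0\,\pa_\theta\chi_1\rangle=-1/s-\langle\chi_0^2\rangle$ and $\gamma(s)\langle\chi_0^2\rangle=1/s$. Thus the right hand side of the third equation is orthogonal to $\chi_0$. Adding the orthogonal projection onto $\chi_0$ to $L_s$ gives an invertible operator which depends smoothly on $s$. Applying its inverse to this right hand side defines $\chi_2$.
\end{proof}

We now let the period and the shape of the lattice vary. For $\eta\ge2$ set
\begin{equation}\label{slow}
\sigma(\eta):=\eta^{-\delta/\beta},\quad\ell(\eta):=\eta^\rho,\quad\theta(\eta):=\frac{\eta^{1-\rho}}{1-\rho},\quad s(\eta):=\gamma^{-1}\Big(\frac{1-\sigma(\eta)}\nu\Big).
\end{equation}
Write $\tc_j(\eta):=\chi_j(\theta(\eta),s(\eta))$ and $D:=\ell\,\pa_\eta$. The function $s(\eta)$ stays in a compact subset of $(0,1)$, and
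\begin{equation}\label{Ds}
D\theta=1,\qquad Ds=O(\ell\sigma/\eta),\qquad D^2s=O(\ell\sigma/\eta).
\end{equation}

Since $\pa_s\chi_0=\chi_0^3/2$, the functions $\pa_s\chi_0$, $\pa_s^2\chi_0$ and $\pa_\theta\pa_s\chi_0$ are smooth multiples of $\chi_0$. By the chain rule, there is therefore a smooth real function $v_1$ with
\begin{equation}\label{v1}
D^2\tc_0=v_1\tc_0,\qquad v_1(\eta)=v_0(\theta(\eta),s(\eta))+O(\ell\sigma/\eta).
\end{equation}
We define $v:=\ell^{-2}v_1$, so that $v(\eta)=O(\eta^{-2\rho})$. For a smooth function $F$ on $[2,\infty)$, let
\[
\T F:=\ell^{1/2}\big(\tc_0+\tc_1D+\tc_2D^2\big)(\ell^{-1/2}F),\qquad|F|_j:=\sum_{i=0}^j\eta^{i-j}|\pa_\eta^iF| .
\]

\begin{proposition}\label{mass}
There is a constant $C$ such that, pointwise on $[2,\infty)$,
\begin{equation}\label{T1}
|\T F-\tc_0F|\le C\big(\ell|F|_1+\ell^2|F|_2\big)
\end{equation}
and
\begin{multline}\label{T2}
\big|\nu(-\pa_\eta^2+v)\T F-(1-\sigma)\tc_0\,\pa_\eta^2F\big|\\
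\le C\big(\eta^{-2}|F|+\sigma\eta^{-1}|F|_1+\ell|F|_3+\ell^2|F|_4\big).
\end{multline}
\end{proposition}

\begin{proof}
Let $f:=\ell^{-1/2}F$. Since $\ell$ is a power of $\eta$,
\begin{equation}\label{Dj}
|\ell^{1/2}D^jf|\le C\ell^j|F|_j,\quad0\le j\le4,
\end{equation}
which proves \eqref{T1}. For every smooth function $G$ we have the Liouville identity
\begin{equation}\label{liou}
\pa_\eta^2(\ell^{1/2}G)=\ell^{-3/2}D^2G+c_\rho\,\eta^{-2}\ell^{1/2}G,\qquad c_\rho:=\rho(\rho-2)/4 .
\end{equation}
Let $\mathcal L:=-D^2+v_1$. Since $\mathcal L\tc_0=0$, it follows that
\begin{multline*}
(-\pa_\eta^2+v+c_\rho\eta^{-2})\T F=\ell^{-3/2}\big[(\mathcal L\tc_1-2D\tc_0)Df\\
+(\mathcal L\tc_2-2D\tc_1-\tc_0)D^2f-(\tc_1+2D\tc_2)D^3f-\tc_2D^4f\big].
\end{multline*}

By Lemma \ref{cell}, \eqref{Ds} and \eqref{v1}, the coefficient of $Df$ is $O(\ell\sigma/\eta)$, and that of $D^2f$ is $\gamma(s)\tc_0+O(\ell\sigma/\eta)$. The other two coefficients are bounded. By \eqref{liou}, $\ell^{-3/2}D^2f=\pa_\eta^2F-c_\rho\eta^{-2}F$, and by \eqref{slow}, $\nu\gamma(s)=1-\sigma$. Now \eqref{T2} follows from \eqref{Dj}, \eqref{T1} and $\eta^{-1}|F|_j\le|F|_{j+1}$.
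\end{proof}

\section{Construction of the transverse wave packet}\label{sec packet}

In this final section we prove Proposition \ref{packet}. We take
\[
U_0:=\frac\nu2\,v+u,\qquad u(\eta):=\frac{\beta B}{2\eps-1}\,\eta^{(2\eps-1)/\beta},
\]
with a real constant $B$ to be chosen. By \eqref{rel}, $U_0(\eta)=O(\eta^{-2\rho})$ and $u'(\eta)=B\eta^{(\alpha-2)/\beta}$.

According to Proposition \ref{mass}, the kinetic energy of the envelope is $-\frac12\pa_y^2+\frac{1-\sigma}2\pa_\eta^2$. In the variables $x=y+\eta$ and $\eta$, this operator is
\begin{equation}\label{kin}
-\frac12\pa_x^2+\frac{1-\sigma}2(\pa_x+\pa_\eta)^2=\Big(-\frac\sigma2\pa_x^2+\pa_x\pa_\eta\Big)+\Big(\frac{1-\sigma}2\pa_\eta^2-\sigma\,\pa_x\pa_\eta\Big).
\end{equation}
The coefficient of $\pa_x^2$ tends to zero as $\eta\to\infty$. The second bracket will be an error term. We are thus led to the operator
\[
h_{\rm eff}:=-\frac{\sigma(\eta)}2\pa_x^2+\pa_x\pa_\eta+u(\eta)+w(kt,x)
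\]
with symbol
\[
\h_t(x,\eta,\xi_1,\xi_2):=\tfrac12\sigma(\eta)\xi_1^2-\xi_1\xi_2+u(\eta)+w(kt,x).
\]
The exponents have been chosen so that
\begin{equation}\label{scale}
\h_t(t^\alpha x,t^\beta\eta,t^{\beta-1}\xi_1,t^{\alpha-1}\xi_2)=t^{2\eps-1}\,\h_1(x,\eta,\xi_1,\xi_2).
\end{equation}

Let $A_k:=Ak^{\delta-2}$. The curve $(Xt^\alpha,Yt^\beta,P_1t^{\beta-1},P_2t^{\alpha-1})$ solves Hamilton's equations for $\h_t$ if and only if
\begin{equation}\label{orbit}
\begin{aligned}
\alpha X&=\sigma(Y)P_1-P_2,&\qquad(\beta-1)P_1&=-A_k(X-x_*k^\alpha),\\
\beta Y&=-P_1,&(\alpha-1)P_2&=-\tfrac12\sigma'(Y)P_1^2-u'(Y).
\end{aligned}
\end{equation}
Set $a:=(1-\delta)/2$ and $b:=(1+\delta)/2$. To a solution of \eqref{orbit} we associate the quadratic form
\begin{multline*}
Q(q,\xi):=\tfrac12\sigma(Y)\xi_1^2+\sigma'(Y)P_1q_2\xi_1-\xi_1\xi_2+\tfrac12A_kq_1^2+\tfrac12c_2q_2^2\\
-a\,q_1\xi_1-b\,q_2\xi_2,\qquad c_2:=\tfrac12\sigma''(Y)P_1^2+u''(Y),
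\end{multline*}
on $\R^2\times\R^2$. Its first five terms are the quadratic part of $\h_1$ at $(X,Y,P_1,P_2)$. The last two come from measuring deviations from the orbit in units of $t^a$ and $t^b$.

\begin{lemma}\label{stable}
The constants $A>0$ and $B,x_*\in\R$ can be chosen such that the following holds on a compact interval $I\subset[1/2,2]$ with $1$ in its interior. The system \eqref{orbit} has a solution which is smooth in $k\in I$, with $1/2\le Y\le4/3$ and $X\ne x_*k^\alpha$, and the matrix of the linear Hamiltonian system of $Q$ has four distinct purely imaginary eigenvalues.
\end{lemma}

\begin{proof}
Three of the equations \eqref{orbit} give
\[
P_1=-\beta Y,\qquad X=x_*k^\alpha-\beta(1-\beta)Y/A_k,\qquad P_2=\sigma(Y)P_1-\alpha X .
\]
In particular, $X\ne x_*k^\alpha$. The remaining equation becomes $Z(Y,k)=0$, where
\[
Z(Y,k):=\alpha(1-\alpha)\Big(x_*k^\alpha-\frac{\beta(1-\beta)Y}{A_k}\Big)+\beta\big(\tfrac12-\eps\big)Y^{\alpha/\beta}+BY^{(\alpha-2)/\beta}.
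\]
For any $A$ and $B$, we can choose $x_*$ such that $Z(1,1)=0$.

At $Y=k=1$ we have $\sigma=1$, $\sigma'P_1=\delta$ and
\[
c_2=\tfrac12\delta(\delta+\beta)+B(\alpha-2)/\beta .
\]
The Hamiltonian system of $Q$ then reads
\begin{align*}
\dot q_1&=-aq_1+\delta q_2+\xi_1-\xi_2,&\dot\xi_1&=a\xi_1-Aq_1,\\
\dot q_2&=-bq_2-\xi_1,&\dot\xi_2&=b\xi_2-\delta\xi_1-c_2q_2 .
\end{align*}
Eliminating $\xi_1$, $q_1$ and $\xi_2$ in turn, we find the characteristic polynomial
\[
\Delta(\lambda)=(\lambda^2-a^2)(\lambda^2-b^2)+A(\lambda^2-ab+\delta b-c_2).
\]
We take $A:=5+a^2+b^2$ and choose $B$ such that $\Delta(0)=4$. Then
\[
\Delta(\lambda)=(\lambda^2+1)(\lambda^2+4).
\]

Using $\alpha=a+\eps$, $\beta=b+\eps$ and $a+b=1$, we compute
\[
\pa_YZ(1,1)=-\frac{\alpha\beta(1-\alpha)(1-\beta)}A+\alpha\big(\tfrac12-\eps\big)+\frac{B(\alpha-2)}\beta=-\frac{\Delta(\eps)}A\ne0 .
\]
The implicit function theorem yields a smooth solution $Y(k)$ near $k=1$. The characteristic polynomial of a real Hamiltonian matrix is real and even. As a polynomial in $\lambda^2$, it therefore has two distinct negative roots for all $k$ near $1$.
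\end{proof}

Let $D_j:=-\I\pa_{q_j}$. We denote by $Q^{\rm w}$ the operator obtained from $Q$ by replacing $\xi_j$ by $D_j$ and $q_j\xi_j$ by $q_jD_j-\I/2$. The form $Q$ is indefinite, but the usual construction of a Gaussian eigenfunction still applies.

\begin{lemma}\label{gauss}
There are symmetric complex $2\times2$ matrices $\Gamma_k$ with $\im\Gamma_k>0$ and real numbers $e(k)$, both smooth in $k\in I$, such that the normalized positive multiple $G_k$ of $\exp(\frac\I2\,q\cdot\Gamma_kq)$ satisfies $Q^{\rm w}G_k=e(k)G_k$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the Hamiltonian matrix of $Q$, and let
\[
[z,z']:=\xi\cdot q'-q\cdot\xi',\qquad z=(q,\xi),\quad z'=(q',\xi'),
\]
be the bilinear symplectic form on $\C^4$. Two eigenvectors of $\mathcal M$ satisfy $[z,z']=0$ unless their eigenvalues add up to zero. Choose eigenvectors $z_1$, $z_2$, smooth in $k$, one for each conjugate pair of eigenvalues. Then $[z_1,z_2]=[z_1,\overline z_2]=0$, and $[z_j,\overline z_j]\ne0$ by non-degeneracy.

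After replacing $z_j$ by $\overline z_j$ if necessary, the Hermitian form $-\I[z,\overline z]=2\im(\xi\cdot\overline q)$ is positive definite on the span of $z_1$, $z_2$. This span is therefore a graph $\xi=\Gamma_kq$, where $\Gamma_k$ is symmetric and $\im\Gamma_k>0$. The span is invariant under $\mathcal M$, so $2Q(z)=[z,\mathcal Mz]$ vanishes on it.

Now $Q^{\rm w}G_k=(Q(q,\Gamma_kq)+e(k))G_k=e(k)G_k$ with a constant $e(k)$ that is smooth in $k$. This constant is real because $Q^{\rm w}$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{packet}]
Let $A$, $B$, $x_*$, $I$ and the solution of \eqref{orbit} be as in Lemma \ref{stable}. We introduce the variables
\[
q_1:=t^{-a}(x-Xt^\alpha),\qquad q_2:=t^{-b}(\eta-Yt^\beta),
\]
so that $\rd x\rd\eta=t\rd q$, and the phase
\[
S:=t^\eps(P_1q_1+P_2q_2)+\frac{t^{2\eps}}{2\eps}\big(\alpha XP_1+\beta YP_2-\h_1(X,Y,P_1,P_2)\big)-e(k)\log t .
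\]
The envelope is defined by
\[
F(t,k;x,\eta):=t^{-1/2}\e^{\I S}\,\widetilde G,\qquad\widetilde G:=\zeta(t^{-\eps/2}q_1)\,\zeta(t^{-\eps/2}q_2)\,G_k(q).
\]
It satisfies $\|F\|\to1$, and \eqref{supp} holds on its support, with $x=y+\eta$.

Each derivative of $\e^{\I S}\widetilde G$ with respect to $q$ costs a factor $t^\eps$ in norm. At fixed $(x,\eta)$ we have $\pa_kq=O(t^\eps)$ and $\pa_tq=O(t^{\eps-1})$ on the support. Since $\eps-a=\beta-1$ and $\eps-b=\alpha-1$, the chain rule gives, for all non-negative integers $m,n,i,j$,
\begin{equation}\label{der}
\|\pa_t^m\pa_k^n\pa_x^i\pa_\eta^jF\|=O\big(t^{(2\eps-1)m+2\eps n+(\beta-1)i+(\alpha-1)j}\big).
\end{equation}

We first show that
\begin{equation}\label{eff}
\|(h_{\rm eff}-\I\pa_t)F\|=O(t^{-1-\eps}).
\end{equation}
By \eqref{scale},
\[
t^{3/2}\e^{-\I S}h_{\rm eff}F=t^{2\eps}\,\h_1\big(X+t^{-\eps}q_1,Y+t^{-\eps}q_2,P_1+t^{-\eps}D_1,P_2+t^{-\eps}D_2\big)\widetilde G .
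\]
There is no ambiguity of ordering here, because $q_2$ commutes with $D_1$. On the other hand, differentiation at fixed $(x,\eta)$ gives
\begin{align*}
-\I t^{3/2}\e^{-\I S}\pa_tF={}&-t^{2\eps}\,\h_1(X,Y,P_1,P_2)\,\widetilde G\\
&+t^\eps\big((\beta-1)P_1q_1+(\alpha-1)P_2q_2-\alpha XD_1-\beta YD_2\big)\widetilde G\\
&+\big(\tfrac\I2-aq_1D_1-bq_2D_2-e(k)-\I t\pa_t\big)\widetilde G,
\end{align*}
where the last derivative is taken at fixed $q$.

We add the two identities and expand $\h_1$ in powers of $t^{-\eps}$. The terms of order $t^{2\eps}$ cancel, and so do those of order $t^\eps$, by \eqref{orbit}. Taylor's formula for $\sigma$ and $u$ yields
\[
t^{3/2}\e^{-\I S}(h_{\rm eff}-\I\pa_t)F=(Q^{\rm w}-e(k)-\I t\pa_t)\widetilde G+t^{-\eps}\sum_{j=0}^2R_jD_1^j\widetilde G,
\]
with $|R_j|\le C|q_2|^{3-j}$ on the support of $\widetilde G$. By Lemma \ref{gauss}, the first term on the right vanishes where the cut-off equals $1$. Its norm therefore decays faster than any power of $t$. The second term has norm $O(t^{-\eps})$ in $L^2(\rd q)$. This proves \eqref{eff}.

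We now return to the variables $(y,\eta)$ and insert the lattice. Let
\[
\widetilde F(t,k;y,\eta):=F(t,k;y+\eta,\eta),\qquad\varphi:=m_*^{-1/2}\,\T\widetilde F,
\]
where $\T$ acts in $\eta$ at fixed $y$, and $m_*:=\langle\chi_0(\cdot,s_\infty)^2\rangle$ with $s_\infty:=\gamma^{-1}(1/\nu)$. Since $\T$ is a differential operator, i) holds.

Put $\Lambda:=t^{\beta-1}$. By \eqref{der}, each derivative of $\widetilde F$ in $y$ or $\eta$ costs a factor $\Lambda$. On the support we have $\eta^{-1}=O(t^{-\beta})=O(\Lambda)$. Hence $|\widetilde F|_j$ has norm $O(\Lambda^j)$, and the corresponding bounds hold for the derivatives of $\widetilde F$ in $t$, $k$ and $y$. By \eqref{exps}, we also have, on the support,
\begin{equation}\label{small}
\sigma=O(t^{-\delta}),\qquad\ell\Lambda=O(t^{-\delta-3\eps}),\qquad\ell\Lambda^3=O(t^{-1-\eps}).
\end{equation}

The operator $\T$ commutes with $\pa_t$, $\pa_k$ and $\pa_y$. Thus \eqref{T1}, \eqref{der} and \eqref{small} give the derivative bounds in ii), as well as
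\[
m_*\|\varphi\|^2=\iint\chi_0(\theta(\eta),s_\infty)^2\,|\widetilde F|^2\rd y\rd\eta+o(1).
\]
Let $\Xi$ be a periodic primitive of $\chi_0(\cdot,s_\infty)^2-m_*$. Then
\[
\chi_0(\theta(\eta),s_\infty)^2=m_*+\ell\,\pa_\eta\big(\Xi(\theta(\eta))\big).
\]
After an integration by parts, the second term contributes $O(t^{-\delta-3\eps})$ to the integral. Hence $\|\varphi\|\to1$, and ii) is proved.

To prove iii), we use \eqref{kin} to write
\begin{align*}
m_*^{1/2}(h-\I\pa_t)\varphi={}&\big(-\tfrac12\pa_y^2+u+w-\I\pa_t\big)(\T-\tc_0)\widetilde F\\
&+\tfrac12\big(\nu(-\pa_\eta^2+v)\T\widetilde F-(1-\sigma)\tc_0\,\pa_\eta^2\widetilde F\big)\\
&+\tc_0\big(\tfrac{1-\sigma}2\pa_\eta^2-\sigma\,\pa_x\pa_\eta\big)F\\
&+\tc_0\,(h_{\rm eff}-\I\pa_t)F,
\end{align*}
where the last two lines are expressed in the variables $(x,\eta)$.

In the first line, $\pa_y^2$ costs a factor $\Lambda^2$, while $u$, $w$ and $\pa_t$ cost $t^{2\eps-1}\le\Lambda^2$. By \eqref{T1} and \eqref{small}, this line has norm $O(t^{-1-\eps})$. By \eqref{T2} and \eqref{small}, the second line has norm
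\[
O\big(t^{-2\beta}+t^{-1-\delta}+t^{-1-\eps}\big)=O(t^{-1-\eps}).
\]
By \eqref{der}, the third line has norm $O(t^{-1-\delta+2\eps})$, which is $O(t^{-1-\eps})$ since $\delta\ge3\eps$. The fourth line is estimated by \eqref{eff}. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} G.~Allaire and A.~Piatnitski, \emph{Homogenization of the Schr\"odinger equation and effective mass theorems}, Comm. Math. Phys. \textbf{258} (2005), 1--22.

\bibitem{De} J.~Derezi\'nski, \emph{Asymptotic completeness of long-range $N$-body quantum systems}, Ann. of Math. \textbf{138} (1993), 427--476.

\bibitem{Gr} G.~M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. \textbf{132} (1990), 73--101.

\bibitem{Hk} M.~N. Hack, \emph{Wave operators in multichannel scattering}, Nuovo Cimento \textbf{13} (1959), 231--236.

\bibitem{Hg} G.~A. Hagedorn, \emph{Semiclassical quantum mechanics. I. The $\hbar\to0$ limit for coherent states}, Comm. Math. Phys. \textbf{71} (1980), 77--93.

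\bibitem{IS} A.~D. Ionescu and W.~Schlag, \emph{Agmon--Kato--Kuroda theorems for a large class of perturbations}, Duke Math. J. \textbf{131} (2006), 397--440.

\bibitem{IO} R.~J. Iorio, Jr. and M.~O'Carroll, \emph{Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials}, Comm. Math. Phys. \textbf{27} (1972), 137--145.

\bibitem{KT} H.~Koch and D.~Tataru, \emph{Carleman estimates and absence of embedded eigenvalues}, Comm. Math. Phys. \textbf{267} (2006), 419--449.

\bibitem{PH} E.~S. Polzik and K.~Hammerer, \emph{Trajectories without quantum uncertainties}, arXiv:1405.3067.

\bibitem{RS3} M.~Reed and B.~Simon, \emph{Methods of Modern Mathematical Physics. III. Scattering Theory}, Academic Press, New York, 1979.

\bibitem{SS} I.~M. Sigal and A.~Soffer, \emph{The $N$-particle scattering problem: asymptotic completeness for short-range systems}, Ann. of Math. \textbf{126} (1987), 35--108.

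\bibitem{Sk} E.~Skibsted, \emph{Asymptotic completeness for short-range $N$-body systems revisited}, arXiv:2410.24078.

\bibitem{Th} L.~E. Thomas, \emph{Asymptotic completeness in two- and three-particle quantum mechanical scattering}, Ann. Physics \textbf{90} (1975), 127--165.

\bibitem{TC} M.~Tsang and C.~M. Caves, \emph{Evading quantum mechanics}, arXiv:1203.2317.

\bibitem{Ya79} D.~R. Yafaev, \emph{On the break-down of completeness of wave operators in potential scattering}, Comm. Math. Phys. \textbf{65} (1979), 167--179.

\bibitem{Ya93} D.~R. Yafaev, \emph{Radiation conditions and scattering theory for $N$-particle Hamiltonians}, Comm. Math. Phys. \textbf{154} (1993), 523--554.

\bibitem{Ya96} D.~R. Yafaev, \emph{New channels of scattering for three-body quantum systems with long-range potentials}, Duke Math. J. \textbf{82} (1996), 553--584.

\bibitem{ZMZ} K.~Zhang, P.~Meystre and W.~Zhang, \emph{Back-action-free quantum optomechanics with negative-mass Bose--Einstein condensates}, arXiv:1304.2459.

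\end{thebibliography}

\end{document}
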